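\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\def\hook{\upharpoonright}
\def\forces{\Vdash}
\def\P{\mathbb P}
\def\I{\mathcal I}
\def\Me{\mathcal M}
\def\Null{\mathcal N}
\def\Kb{\mathcal K}
\def\baire{\omega^\omega}
\def\mfa{\mathfrak a}
\def\mfb{\mathfrak b}
\def\mfd{\mathfrak d}
\def\ZFC{\mathsf{ZFC}}
\def\GCH{\mathsf{GCH}}
\def\CH{\mathsf{CH}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}

\title[Higher Bounding and Almost Disjointness Numbers]{Separating the Higher Bounding and Almost Disjointness Numbers over $L$}
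\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been asked whether $\mfb_\kappa<\mfa_\kappa$ is consistent for an uncountable regular cardinal $\kappa$. I show that $\mfb_{\omega_1}<\mfa_{\omega_1}$ can be forced over $L$ without adding reals, starting from an Erd\H{o}s cardinal of countable order. In particular this inequality does not imply that $0^\sharp$ exists. With larger Erd\H{o}s cardinals the proof works at every successor cardinal, including successors of singular cardinals. The main step is a preservation theorem: iterated almost disjoint forcing on $\nu^+$ adds no large eventually different family of functions from $\nu^+$ to $\nu$. As a consequence, the almost disjointness numbers of the null, meager and $\sigma$-compact ideals can exceed all nine of Switzer's higher dimensional bounding numbers.
\end{abstract}

\maketitle

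\section{Introduction}

An ideal $\I$ on a set $X$ gives rise to cardinal characteristics in two ways. One can compare functions on $X$ modulo $\I$, which leads to bounding and dominating numbers. One can also look at maximal families of $\I$-positive sets whose pairwise intersections lie in $\I$, which leads to almost disjointness numbers. For the ideal of bounded subsets of a regular cardinal $\kappa$ these are $\mfb_\kappa$, $\mfd_\kappa$ and $\mfa_\kappa$, and $\kappa^+\leq\mfb_\kappa\leq\mfa_\kappa$ holds in $\ZFC$.

Switzer \cite{Switzer} carried out the first construction for the ideals $\Null$, $\Me$ and $\Kb$ generated by the null, meager and $\sigma$-compact subsets of Baire space. This produced the higher dimensional cardinals $\mfb(R_\I)$ and $\mfd(R_\I)$, for $R\in\{\in^*,\leq^*,\neq^*\}$. His paper ends by proposing the second construction, whose result I denote by $\mfa(\I)$. The first thing to ask about $\mfa(\I)$ is whether it is different from the bounding numbers. Under $\CH$, which is the setting of the consistency results in \cite{Switzer}, this turns out to be the question whether $\mfb_{\omega_1}<\mfa_{\omega_1}$ is possible.

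For $\kappa=\omega$ Shelah \cite{Sh84} proved the consistency of $\aleph_1=\mfb<\mfa$. That model has no direct analogue at an uncountable regular $\kappa$. Blass, Hyttinen and Zhang \cite{BHZ} showed that $\mfd_\kappa=\kappa^+$ implies $\mfa_\kappa=\kappa^+$, and Raghavan and Shelah \cite{RS} weakened the hypothesis to $\mfb_\kappa=\kappa^+$. Whether $\mfb_\kappa<\mfa_\kappa$ is consistent for any uncountable regular $\kappa$ is Problem 4.1 of Fischer and Soukup \cite{FS}. I show that it can hold at $\omega_1$, and that it can be forced over the constructible universe. Below $E(\zeta)$ is the Erd\H{o}s cardinal of order $\zeta$, that is, the least $\mu$ with $\mu\to(\zeta)^{<\omega}_2$, and $\nu^4$ is an ordinal power.

\begin{theorem}\label{thmL}
If $E(\omega^4)$ exists, then in $L$ there is a $\sigma$-closed, $\aleph_2$-c.c.\ forcing notion which forces $\CH$ and $\mfb_{\omega_1}<\mfa_{\omega_1}$.
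\end{theorem}

This is the case $\nu=\omega$ of the next theorem, in which $\nu$ may be regular or singular.

\begin{theorem}\label{main}
Assume $\GCH$. Let $\nu$ be an infinite cardinal and $\kappa=\nu^+$. Suppose that $\mu=E(\nu^4)$ exists and let $\lambda>\mu$ be regular. There is a ${<}\kappa$-closed, $\kappa^+$-c.c.\ forcing notion which forces the following.
\begin{enumerate}
\item $\mfb_\kappa=\mu<\mfa_\kappa=\mfd_\kappa=2^\kappa=\lambda$.
\item If $\mathcal A$ is an almost disjoint family on $\kappa$ of size less than $\lambda$ and $\mathcal B\subseteq\mathcal A$, then there is an $X\subseteq\kappa$ with $\mathcal B=\{A\in\mathcal A\mid A\cap X\text{ is bounded}\}$.
\end{enumerate}
\end{theorem}

Item (2) is Solovay's coding lemma at $\kappa$. On $\omega$ it provably fails for some family of size at most $\mfb$, see \cite{BMZ}. For the higher dimensional cardinals I obtain the following.

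\begin{corollary}\label{corideal}
In the model of Theorem \ref{thmL}, $\mfb(R_\I)<\mfa(\mathcal J)$ for every $R\in\{\in^*,\leq^*,\neq^*\}$ and all $\I,\mathcal J\in\{\Null,\Me,\Kb\}$.
\end{corollary}

The forcing is the obvious one: iterate the almost disjoint forcing of Jensen and Solovay \cite{JS}, moved to $\kappa$, for all almost disjoint families. The work lies in keeping $\mfb_\kappa$ small. To do so I show that the iteration does not add $\mu$ many eventually different functions from $\kappa$ to $\nu$. The proof compares $\kappa$ many copies of a name for such a function. For $\kappa=\omega_1$ one would like to index the copies by uncountably many indiscernibles, but these are not available in $L$. Instead the copies are arranged in a tree, and at each step of the argument the part of the tree built so far is placed anew on one fixed countable set of indiscernibles.

Several ingredients are borrowed. Combining Erd\H{o}s indiscernibles with conditions that are generic for their hulls goes back to Silver's proof of the consistency of Chang's conjecture. Trees of generic conditions appear in his work on Kurepa trees \cite{Silver}. Coherent systems of models indexed by finite sets are used by Shelah in \cite{Sh92}. The recent preprint \cite{scale} shows that a single coding forcing of a related kind, applied to a scale set, preserves unbounded families.

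Section 2 defines $\mfa(\I)$ and contains two elementary reductions. Section 3 proves the preservation theorem and deduces the results above. Section 4 lists what is left open. The rest of this introduction fixes notation.

An {\em almost disjoint family} on $\kappa$ is a family of unbounded subsets of $\kappa$ with pairwise bounded intersections. The cardinal $\mfa_\kappa$ is the least size of a maximal such family with at least $\kappa$ members. Two functions on $\kappa$ are {\em eventually different} if they agree only on a bounded set. For $f,g$ defined on $\baire$, $f\mathrel{R_\I}g$ means that $f(x)\mathrel{R}g(x)$ for all $x$ outside a set in $\I$. The bounding and dominating numbers of this relation are $\mfb(R_\I)$ and $\mfd(R_\I)$. Stronger forcing conditions are smaller. I use the following two facts.

\begin{fact}[Brendle and Switzer, Main Theorem 1.2 of \cite{BS}]\label{factBS}
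Under $\CH$, $\mfb(R_\I)=\mfb_{\omega_1}$ and $\mfd(R_\I)=\mfd_{\omega_1}$ for all $R\in\{\in^*,\leq^*,\neq^*\}$ and $\I\in\{\Null,\Me,\Kb\}$.
\end{fact}

\begin{fact}[Silver, see Sections 7 and 9 of \cite{Kanamori}]\label{factE}
Let $\zeta$ be an infinite limit ordinal and suppose that $\mu=E(\zeta)$ exists.
\begin{enumerate}
\item $\mu$ is strongly inaccessible.
\item Every structure in a countable language whose universe includes $\mu$ has a set of indiscernibles $I\subseteq\mu$ of order type $\zeta$.
\item If $\zeta<\omega_1^L$, then $L$ satisfies that $E(\zeta)$ exists.
\end{enumerate}
\end{fact}

\section{A Higher Dimensional Variant of the Almost Disjointness Number}

A partition of $\baire$ into countably many positive sets is a maximal almost disjoint family modulo any $\sigma$-ideal. Countable families are therefore excluded from the definition.

\begin{definition}
For $\I\in\{\Null,\Me,\Kb\}$, $\mfa(\I)$ is the least size of an uncountable family of $\I$-positive subsets of $\baire$ which has pairwise intersections in $\I$ and is maximal with this property.
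\end{definition}

\begin{proposition}\label{aI}
Under $\CH$, $\mfa(\I)=\mfa_{\omega_1}$ for each $\I\in\{\Null,\Me,\Kb\}$.
\end{proposition}

\begin{proof}
The ideal $\I$ is a proper $\sigma$-ideal which contains all singletons and has a base of size $\aleph_1$. So it has a strictly increasing base of length $\omega_1$. Hence there is a surjection $\varphi:\baire\to\omega_1$ such that $Y\in\I$ if and only if $\varphi[Y]$ is countable. The preimages under $\varphi$ of the members of a maximal almost disjoint family on $\omega_1$ form a maximal family modulo $\I$. Thus $\mfa(\I)\leq\mfa_{\omega_1}$.

Conversely, let $\mathcal B$ be an uncountable maximal family modulo $\I$, and choose $\aleph_1$ of its members. By recursion pick a set $T$ on which $\varphi$ is injective and which meets each chosen member in an uncountable set. Then $|T|=\aleph_1$, and a subset of $T$ is in $\I$ exactly when it is countable. So the uncountable sets of the form $B\cap T$ with $B\in\mathcal B$ form an uncountable maximal almost disjoint family on $T$.
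\end{proof}

Corollary \ref{corideal} follows from Theorem \ref{thmL}, Fact \ref{factBS} and this proposition. The next lemma is the way $\mfb_\kappa$ will be kept small.

\begin{lemma}\label{transversal}
Let $\kappa=\nu^+$ and suppose that there is no family of $\mu$ pairwise eventually different functions from $\kappa$ to $\nu$. Then $\mfb_\kappa\leq\mu$. If moreover $2^\nu=\kappa$ and $2^\kappa>\mu$, then $\mfd_\kappa=2^\kappa$.
\end{lemma}

\begin{proof}
Given $g\in\kappa^\kappa$, fix an injection of $g(\alpha)+1$ into $\nu$ for each $\alpha<\kappa$. Composing with these injections shows that every eventually different family which is eventually dominated by $g$ has size less than $\mu$. In particular there is no $<^*$-increasing sequence of length $\mu+1$, so $\mfb_\kappa\leq\mu$.

If $2^\nu=\kappa$, coding initial segments of subsets of $\kappa$ by ordinals gives an eventually different family of size $2^\kappa$ in $\kappa^\kappa$. Hence $2^\kappa\leq\mfd_\kappa\cdot\mu$.
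\end{proof}

\section{Consistency Results}

Throughout this section assume $\GCH$, and fix an infinite cardinal $\nu$, $\kappa=\nu^+$ and $\mu=E(\nu^4)$. Since $\mu$ is inaccessible and larger than $\nu$, it is larger than $\kappa$.

\subsection{Generalizing Almost Disjoint Forcing}

It is convenient to define the iteration directly, so that no names occur in the conditions.

\begin{definition}
The forcing notions $\P_\xi$ for $\xi\leq\lambda$ are defined by recursion. At each stage $\eta<\lambda$ one chooses an ordinal $\theta_\eta$ and a sequence $\langle\dot A^\eta_a\mid a<\theta_\eta\rangle$ of $\P_\eta$-names for subsets of $\kappa$.

A condition in $\P_\xi$ is a function $p$ with $\dom(p)\in[\xi]^{<\kappa}$ whose values are pairs $p(\eta)=(x^p_\eta,F^p_\eta)$. Here $x^p_\eta\in2^{<\kappa}$ is the {\em stem} and $F^p_\eta\in[\theta_\eta]^{<\kappa}$ is the {\em side part}. Let $q\leq p$ if $\dom(q)\supseteq\dom(p)$ and the following hold for every $\eta\in\dom(p)$.
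\begin{enumerate}
\item $x^q_\eta\supseteq x^p_\eta$ and $F^q_\eta\supseteq F^p_\eta$.
\item If $a\in F^p_\eta$, $\alpha\notin\dom(x^p_\eta)$ and $x^q_\eta(\alpha)=1$, then $q\hook\eta\forces_{\P_\eta}\alpha\notin\dot A^\eta_a$.
\end{enumerate}
Write $\P=\P_\lambda$. The iteration is {\em admissible} if, whenever $\theta_\eta\geq\mu$, $\P_\eta$ forces that $\dot A^\eta_a\cap\dot A^\eta_b$ is bounded for all $a<b<\theta_\eta$.
\end{definition}

Thus families of size less than $\mu$ are arbitrary, while larger ones must be almost disjoint. It is routine to check that $\leq$ is a partial order, and that $q\leq p$ implies $q\hook\eta\leq p\hook\eta$. A condition can always be extended by adding coordinates, by enlarging side parts, or by appending zeros to stems.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item $\P_\eta$ is a complete suborder of $\P$, and $p\mapsto p\hook\eta$ is a projection.
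\item Every directed $H\subseteq\P$ of size less than $\kappa$ has a lower bound $\bigwedge H$, obtained by taking unions of domains, stems and side parts.
\item Suppose that fewer than $\kappa$ conditions are given, any two of which have equal stems at their common coordinates. Then their union, formed in the same way, extends each of them.
\item $\P$ is ${<}\kappa$-closed and has the $\kappa^+$-c.c.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), if $w\in\P_\eta$ and $w\leq p\hook\eta$, then $w\cup p\hook[\eta,\lambda)$ extends both $w$ and $p$.

For (2), let $q=\bigwedge H$ and show by induction on $\xi$ that $q\hook\xi\leq p\hook\xi$ for all $p\in H$. Suppose that $\eta<\xi$, $a\in F^p_\eta$, $\alpha\notin\dom(x^p_\eta)$ and $x^q_\eta(\alpha)=1$. Some $p'\leq p$ in $H$ has $x^{p'}_\eta(\alpha)=1$. Then $p'\hook\eta$ forces $\alpha\notin\dot A^\eta_a$, and $q\hook\eta\leq p'\hook\eta$ by induction.

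In (3) no stem is lengthened, so the second clause in the definition of $\leq$ is vacuous. Item (4) follows from (2), (3) and the $\Delta$-system lemma, since $\kappa^{<\kappa}=\kappa$.
\end{proof}

By (1), if $p$ forces $\alpha\notin\dot A^\eta_a$ or $\dot A^\eta_a\cap\dot A^\eta_b\subseteq\beta$, then so does $p\hook\eta$. I use this without comment. For a generic $G\subseteq\P$, let $X_\eta$ be the set of $\alpha$ such that $x^p_\eta(\alpha)=1$ for some $p\in G$.

\begin{lemma}\label{generic}
The set $X_\eta\cap A^\eta_a$ is bounded for every $a<\theta_\eta$. Suppose that $B\in V[G\cap\P_\eta]$ is a subset of $\kappa$ and that $B\setminus\bigcup_{a\in F}A^\eta_a$ is unbounded for every $F\in[\theta_\eta]^{<\kappa}$. Then $X_\eta\cap B$ is unbounded.
\end{lemma}

\begin{proof}
A condition $p$ with $a\in F^p_\eta$ forces that $X_\eta\cap A^\eta_a\subseteq\dom(x^p_\eta)$, and such conditions are dense. Now let $\eta\in\dom(p)$ and suppose that $p\hook\eta$ forces the hypothesis on $B$. Extend $p\hook\eta$ to decide an arbitrarily large $\alpha\in B\setminus\bigcup_{a\in F^p_\eta}A^\eta_a$. Then extend the stem at $\eta$ by zeros up to $\alpha$ and by a one at $\alpha$.
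\end{proof}

Here is the preservation theorem. Its proof takes up the next two subsections.

\begin{theorem}\label{preserve}
Every admissible iteration, of any length, forces that there is no family of $\mu$ pairwise eventually different functions from $\kappa$ to $\nu$.
\end{theorem}

Suppose towards a contradiction that $p^*\in\P$ forces that $\langle\dot f_a\mid a<\mu\rangle$ is such a family. Put $\theta_\lambda=\mu$. For $a<\mu$ let $\dot A^\lambda_a$ be a $\P$-name for
\[
\{\nu\cdot\alpha+\dot f_a(\alpha)\mid\alpha<\kappa\}
\]
if $p^*$ is in the generic filter, and for the empty set otherwise. These sets are forced to have pairwise bounded intersections.

\subsection{Generic Filters for Hulls of Indiscernibles}

Fix a large regular $\chi$ and a well-order $\lhd$ of $H(\chi)$. Let $\mathfrak A$ be $(H(\chi),\in,\lhd)$ with constants for $\nu$, $\mu$, $\lambda$, $p^*$, the iteration and the sequences of names above. ``Definable'' will mean definable in $\mathfrak A$. The first lemma is a well known property of Erd\H{o}s cardinals, going back to Silver. I include the proof for completeness.

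\begin{lemma}\label{indisc}
There is an $I\subseteq\mu$ of order type $\nu^4$ such that the following hold for every $\delta\in I$.
\begin{enumerate}
\item Every ordinal below $\mu$ which is definable from ordinals below $\delta$ is below $\delta$. In particular $\kappa<\delta$.
\item $I\setminus\delta$ is a set of indiscernibles for $\mathfrak A$ with parameters from $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take indiscernibles $I\subseteq\mu$ of order type $\nu^4$ with $\min I$ as small as possible. Let $\tau$ be a definable function whose value on each increasing $n$-tuple $\bar a$ from $I$ is an ordinal below $\min\bar a$. Then $\tau$ is constant on these tuples. Otherwise, cut $I$ into consecutive $n$-tuples. The values of $\tau$ on them are strictly increasing, and they form a set of indiscernibles of type $\nu^4$ with a smaller minimum.

For (1), let $C\subseteq\mu$ be the club of closure points of a definable function, and suppose that the members of $I$ are not in $C$. Then $\sup(C\cap\delta)$ is constant on $I$. Hence so is $\alpha=\min(C\setminus\delta)$, and $I\subseteq\alpha<\mu$. Consider the $\lhd$-least $2$-coloring of $[\alpha]^{<\omega}$ with no homogeneous set of type $\nu^4$. It is definable from $\min I$, so $I\setminus\{\min I\}$ is homogeneous for it, a contradiction.

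For (2), by (1) it suffices to consider a single parameter. Suppose that two increasing tuples $\bar a,\bar b$ from $I\setminus\delta$ disagree on a formula $\psi(\alpha,\cdot)$ with $\alpha<\delta$. By comparing both with a later tuple we may assume that $\bar a$ lies below $\bar b$. The least such $\alpha$ is a definable function of $\bar a\bar b$ with value below $\min\bar a$, so it is constant. Then three consecutive tuples disagree pairwise on $\psi(\alpha,\cdot)$, which is absurd.
\end{proof}

Let $\gamma$ be the ordinal $\nu\cdot\nu$. Since $\omega\cdot\gamma+\omega\leq\nu^4$, an initial segment of $I$ can be cut into consecutive {\em blocks}
\[
J<I_0<I_1<\dots<I_k<\dots<I_\gamma,
\]
each of order type $\omega$. For $\beta\leq\kappa$ and finite $u\subseteq\gamma+1$, let $N(\beta,u)\prec\mathfrak A$ consist of the sets definable from elements of $\beta\cup J\cup\bigcup_{k\in u}I_k$. As usual $n=\{0,\dots,n-1\}$, so $N(\beta,n)\subseteq N(\beta,n+1)$.

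Let $e:u\to v$ be an increasing map between finite subsets of $\gamma+1$. By Lemma \ref{indisc} it induces an elementary embedding $\hat e:N(\kappa,u)\to N(\kappa,v)$. This embedding fixes $\kappa\cup J$ pointwise and maps each $I_k$ onto $I_{e(k)}$ in increasing order. It maps $N(\beta,u)$ onto $N(\beta,e[u])$, and $e\mapsto\hat e$ respects composition. Write
\[
\pi_u:N(\kappa,|u|)\to N(\kappa,u)
\]
for the isomorphism induced by the increasing enumeration of $u$.

Call $\beta$ {\em good} if $\nu<\beta<\kappa$ and $N(\beta,\emptyset)\cap\kappa=\beta$. The good ordinals form a club in $\kappa$.

\begin{lemma}\label{hulls}
\leavevmode
\begin{enumerate}
\item $N(\beta,u)\cap N(\kappa,v)=N(\beta,u\cap v)$.
\item If $\theta\in N(\beta,n)\cap\mu$, then $N(\beta,n+1)\cap\theta\subseteq N(\beta,n)$.
\item If $\beta$ is good, then $N(\beta,u)\cap\kappa=\beta$ for every $u$.
\end{enumerate}
\end{lemma}

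\begin{proof}
For (1), argue by induction on $|u\mathbin{\triangle}v|$. Let $y=\tau(\bar a)=\tau'(\bar b)$ witness that $y$ is in both models, where $\bar a$ and $\bar b$ list the indiscernibles used. Let $k=\min(u\mathbin{\triangle}v)$. Let $K$ be the last block before $I_k$ which is either $J$ or indexed in $u\cap v$.

Suppose that $k\in u$. Move the entries of $\bar a$ which lie in $I_k$ into $K$, above all entries of $\bar a$ and $\bar b$ already there. This changes neither $\bar b$ nor the order pattern of $\bar a\bar b$. So the equation remains true, and $y\in N(\beta,u\setminus\{k\})$. If $k\in v$, then in the same way $y\in N(\kappa,v\setminus\{k\})$. In both cases the induction hypothesis applies.

For (2), let $y=\tau(\bar a,\bar b)<\theta$, where $\bar b$ comes from $I_n$ and $\bar a$ from the earlier blocks. By Lemma \ref{indisc}(1) there is a $\delta$ in the block preceding $I_n$ which is above $\bar a$ and $\theta$. By Lemma \ref{indisc}(2), with $y$ as a parameter, $y=\tau(\bar a,\bar b')$ for a tuple $\bar b'$ above $\delta$ in that same block.

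For (3), apply (2) repeatedly with $\theta=\kappa$, and then apply $\pi_u$.
\end{proof}

Let $\beta$ be good and $N=N(\beta,u)$. A set $g$ is {\em $N$-generic} if it is a filter on $\P\cap N$ which meets every dense subset of $\P$ belonging to $N$. Since $|N|=\nu$, the condition $\bigwedge g$ exists. Every member of $N$ of size less than $\kappa$ is a subset of $N$. So by density $\bigwedge g$ has domain $N\cap\lambda$, all its stems have length $\beta$, and its side part at $\eta$ is $N\cap\theta_\eta$. Note also that the union of an increasing chain of filters, generic for models $N(\beta_i,u)$ with the $\beta_i$ increasing and bounded in $\kappa$, is $N(\sup_i\beta_i,u)$-generic.

\begin{lemma}\label{extend}
\leavevmode
\begin{enumerate}
\item Let $\mathcal U$ be a family of finite subsets of $\gamma+1$ which is closed under intersections. Let $\beta$ be good, and for $u\in\mathcal U$ let $g_u$ be $N(\beta,u)$-generic, with $g_u\subseteq g_v$ whenever $u\subseteq v$. Then the conditions $\bigwedge g_u$ have equal stems at their common coordinates.
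\item For every $w\in\P$ and $\beta<\kappa$ there are $w'\leq w$ and a good $\beta'>\beta$ such that
\[
G(w',\beta',u)=\{p\in\P\cap N(\beta',u)\mid w'\leq p\}
\]
is $N(\beta',u)$-generic for every finite $u\subseteq\gamma+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a common coordinate of $\bigwedge g_u$ and $\bigwedge g_v$ lies in $N(\beta,u\cap v)$ by Lemma \ref{hulls}(1). Both stems there extend the stem of $\bigwedge g_{u\cap v}$, and all three have length $\beta$.

For (2), choose $w=w_0\geq w_1\geq\cdots$ and good $\beta<\beta_0<\beta_1<\cdots$ such that, for every $u$ and every maximal antichain $D\in N(\beta_m,u)$, the condition $w_{m+1}$ extends a member of $D\cap N(\beta_{m+1},u)$. There are only $\nu$ many pairs $(u,D)$, so closure provides a $w_{m+1}$ which extends a member of each $D$. By the chain condition $D$ has an enumeration of length at most $\kappa$ in $N(\beta_m,u)$, so it suffices to take $\beta_{m+1}$ above the indices of the members used.

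Let $w'=\bigwedge_m w_m$ and $\beta'=\sup_m\beta_m$. Then $G(w',\beta',u)$ is upward closed and meets every dense set in $N(\beta',u)$. It is directed because, given two conditions, the conditions which extend both or are incompatible with one of them form a dense set.
\end{proof}

Next I build generic filters for $\kappa$ many indices, all at a single $\beta$. There are only $\nu$ many blocks, so the filters will live on the models $N(\beta,n)$. For finite sets of ordinals $u\subseteq v$, let $\sigma_{uv}:N(\kappa,|u|)\to N(\kappa,|v|)$ be induced by the map which sends $m$ to the position in $v$ of the $m$th element of $u$. If $u$ is an initial segment of $v$, then $\sigma_{uv}$ is the inclusion. If $v\subseteq\gamma+1$, then $\pi_v\circ\sigma_{uv}=\pi_u$.

\begin{definition}
Let $\mathcal U$ be a family of finite sets of ordinals which is closed under subsets, and let $\beta$ be good. A {\em system on $\mathcal U$ at $\beta$} is a sequence $\langle g_u\mid u\in\mathcal U\rangle$ such that each $g_u$ is $N(\beta,|u|)$-generic and $\sigma_{uv}[g_u]\subseteq g_v$ whenever $u\subseteq v$.
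\end{definition}

\begin{lemma}\label{system}
There are a good $\beta$ and a system $\langle g_u\mid u\in[\kappa]^{<\omega}\rangle$ at $\beta$ with $p^*\in g_\emptyset$.
\end{lemma}

\begin{proof}
First, every system $\langle g_u\rangle$ on some $\mathcal U\subseteq[\gamma]^{<\omega}$ can be {\em extended}: there is a system $\langle g'_u\rangle$ on all of $[\gamma]^{<\omega}$, at a larger good ordinal, with $g_u\subseteq g'_u$ for $u\in\mathcal U$. Indeed, the conditions $\bigwedge\pi_u[g_u]$ have a common extension $w$ by Lemmas \ref{extend}(1) and \ref{basic}(3). Apply Lemma \ref{extend}(2) to $w$ and let $g'_u=\pi_u^{-1}[G(w',\beta',u)]$.

Let $\rho=\cf(\nu)$. Fix a sequence $\langle c_t\mid t<\kappa\rangle$ of functions from $\rho$ to $\nu$ which is strictly increasing modulo bounded sets. It exists because any $\nu$ functions are bounded: in $\nu^\nu$ if $\nu$ is regular, and otherwise in $\prod_{i<\rho}\nu_i^+$, for cardinals $\nu_i$ increasing to $\nu$. By $\GCH$, for each $i<\rho$ there is an injection $o_i$ from the set of functions $i\to\nu$ into $\nu$. Define $e_i:\kappa\to\gamma$ by
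\[
e_i(t)=\nu\cdot c_t(i)+o_i(c_t\hook i).
\]
These maps have two properties. The value $e_j(t)$ determines $e_i(t)$ for all $i\leq j$. And for every finite $u\subseteq\kappa$, the map $e_i$ is strictly increasing on $u$ for all sufficiently large $i$.

By recursion on $j<\rho$ I construct systems $\langle g^j_v\mid v\in[\gamma]^{<\omega}\rangle$ at increasing good ordinals $\beta^j$ with the following property.
\begin{itemize}
\item[$(*)$] If $i\leq j$ and $e_l$ is strictly increasing on $u$ for every $l\in[i,j]$, then $g^i_{e_i[u]}\subseteq g^j_{e_j[u]}$.
\end{itemize}
For $j=0$ apply Lemma \ref{extend}(2) to $p^*$ and pull back as above.

Let $0<j\leq\rho$. Let $\mathcal V_j$ be the family of finite $u\subseteq\kappa$ for which there is an $i<j$ such that $e_l$ is strictly increasing on $u$ for every $l\in[i,j)$. For such $u$ and $i$ put
\[
g^{<j}_u=\bigcup_{i\leq l<j}g^l_{e_l[u]}.
\]
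By $(*)$ this union is increasing and does not depend on $i$. So $\langle g^{<j}_u\mid u\in\mathcal V_j\rangle$ is a system at $\sup_{l<j}\beta^l$.

Suppose that $j<\rho$, and consider those $u\in\mathcal V_j$ on which $e_j$ is strictly increasing. The set $e_j[u]$ determines each of the tuples $\langle e_l(t)\mid t\in u\rangle$ for $l<j$, so it determines $g^{<j}_u$. Hence $e_j[u]\mapsto g^{<j}_u$ is a well defined system on a subfamily of $[\gamma]^{<\omega}$. Let $\langle g^j_v\rangle$ extend it. Then $(*)$ continues to hold.

Finally $\mathcal V_\rho=[\kappa]^{<\omega}$, so $g_u=g^{<\rho}_u$ is as required.
\end{proof}

\subsection{The Preservation Theorem}

Fix $\beta$ and $\langle g_u\mid u\in[\kappa]^{<\omega}\rangle$ as in Lemma \ref{system}, and write $N_n=N(\beta,n)$.

Let me first describe the argument. At each step $t<\kappa$ we try to combine $g_{\{t\}}$ with the decisions made so far. This can fail if a point that is already in some stem belongs to a set which $g_{\{t\}}$ promises to avoid. Suppose that steps $s<t$ fail for the same reason, at coordinate $\xi$. Then two different members of an almost disjoint family share a point $\alpha\geq\beta$. The filter $g_{\{s,t\}}$ forbids this, so the attempt to use $g_{\{s,t\}}$ must fail below $\xi$. The same reasoning applies to pairs, triples and so on, and it produces a descending sequence of ordinals.

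\begin{proof}[Proof of Theorem \ref{preserve}]
By recursion on $t<\kappa$ I construct a good $\beta_t>\beta$ and a set $T_t\subseteq[t]^{<\omega}$ which is closed under initial segments. Each $u\in T_t$ carries an $N(\beta_t,|u|)$-generic filter $h^t_u$ and an ordinal $\xi_u\in N_{|u|}$. The ordinal $\xi_u$ is fixed when $u$ enters the tree. The following will hold.
\begin{enumerate}[label=(\roman*)]
\item If $u$ is a proper initial segment of $v\in T_t$, then $h^t_u\subseteq h^t_v$ and $\xi_v<\xi_u$.
\item If $u\in T_t$ and $p\in g_u$, then $p\hook\xi_u\in h^t_u$.
\item $\beta_t$, $T_t$ and $h^t_u$ increase continuously with $t$, and $\beta_t<\beta_{t+1}$.
\end{enumerate}
Let $T_0=\{\emptyset\}$ and $\xi_\emptyset=\lambda+1$. Obtain $\beta_0$ and $h^0_\emptyset\supseteq g_\emptyset$ by applying Lemma \ref{extend}(2) to $\bigwedge g_\emptyset$. At limit steps take unions.

\medskip
\noindent{\em The successor step.} Since $|T_t|\leq\nu$, there is an injection $d:T_t\to\gamma$ which sends the nodes of size $n$ into $[\nu\cdot n,\nu\cdot(n+1))$. For $u\in T_t$ let
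\[
\bar u=\{d(u')\mid u'\text{ is a nonempty initial segment of }u\},\qquad u^+=\bar u\cup\{\gamma\},
\]
where $u$ counts as an initial segment of itself. Then $|\bar u|=|u|$. If $z$ is the longest common initial segment of $u$ and $v$, then $\bar u\cap\bar v=\bar z$ and $u^+\cap v^+=z^+$. Put
\[
r_u=\bigwedge\pi_{\bar u}[h^t_u],\qquad q_u=\bigwedge\pi_{u^+}[g_{u\cup\{t\}}].
\]
By (i) and Lemma \ref{extend}(1), the $r_u$ have equal stems at their common coordinates. Since $\langle g_u\rangle$ is a system, the same is true of the $q_u$.

Define a condition $w$ as follows. Its domain is the union of the domains of all $r_u$ and all $q_u$. Its side part at $\eta$ is the union of all their side parts at $\eta$. Its stem at $\eta$ is the common stem of the $r_u$ if $\eta$ is in the domain of some $r_u$, and the common stem of the $q_u$ otherwise. Then $w\leq r_u$ for every $u$, although $w$ need not extend $q_u$.

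Apply Lemma \ref{extend}(2) to $w$ and $\beta_t$ to get $w'$ and $\beta_{t+1}$. For $u\in T_t$ of size $n$ let
\[
H^t_u=\pi_{u^+}^{-1}[G(w',\beta_{t+1},u^+)],\qquad h^{t+1}_u=\pi_{\bar u}^{-1}[G(w',\beta_{t+1},\bar u)].
\]
These filters are generic for $N(\beta_{t+1},n+1)$ and $N(\beta_{t+1},n)$ respectively, and
\begin{equation}\label{eq1}
h^t_u\subseteq h^{t+1}_u\subseteq H^t_u.
\end{equation}
Let $\sigma_n$ be induced by the map from $n+1$ to $n+2$ which fixes $0,\dots,n-1$ and sends $n$ to $n+1$. If $v\in T_t$ is an immediate successor of $u$, then $\pi_{v^+}\circ\sigma_n=\pi_{u^+}$. Therefore
\begin{equation}\label{eq2}
\sigma_n[H^t_u]\subseteq H^t_v.
\end{equation}

Call a triple $(\xi,\alpha,a)$ a {\em conflict for $(u,t)$} if all of the following hold, where $n=|u|$.
\begin{itemize}
\item $\xi\in N_n\cap\xi_u$, $\beta\leq\alpha<\beta_t$ and $a\in(N_{n+1}\setminus N_n)\cap\theta_\xi$.
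\item Some member of $H^t_u$ forces $\alpha\in\dot A^\xi_a$.
\item Either $\xi=\lambda$, or some $p\in h^t_u$ has $x^p_\xi(\alpha)=1$.
\end{itemize}

\begin{claim}\label{alive}
Let $u\in T_t$ have size $n$, and let $\xi\in N_n$ with $\xi\leq\min\{\xi_u,\lambda\}$. If no conflict for $(u,t)$ has first entry below $\xi$, then $p\hook\xi\in H^t_u$ for every $p\in g_{u\cup\{t\}}$.
\end{claim}

\begin{proof}[Proof of Claim]
Write $\pi=\pi_{u^+}$, and note that $\pi$ extends $\pi_{\bar u}$. It suffices to show that $w'\leq q_u\hook\pi(\xi)$. Fix $\eta\in\dom(q_u)$ with $\eta<\pi(\xi)$. The side part of $w$ at $\eta$ contains that of $q_u$, and $w'\leq w$. So the requirement in the definition of $\leq$ holds for all $\alpha$ beyond the stem of $w$, and only the stem of $w$ needs to be examined.

Suppose first that $\eta\notin N(\beta,\bar u)$. By Lemma \ref{hulls}(1), $N(\beta,u^+)\cap N(\beta_t,\bar v)\subseteq N(\beta,\bar u)$ for every $v\in T_t$. So $\eta$ is not in the domain of any $r_v$. Hence $w$ and $q_u$ have the same stem at $\eta$, and there is nothing more to check.

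Now suppose that $\eta\in N(\beta,\bar u)$. Then the stem of $w$ at $\eta$ is that of $r_u$, which has length $\beta_t$. By (ii), $r_u$ extends $\pi(p\hook\xi_u)$ for every $p\in g_u$. Since $g_u\subseteq g_{u\cup\{t\}}$ and $\eta<\pi(\xi_u)$, the stem of $r_u$ at $\eta$ extends that of $q_u$. Let $\alpha\in[\beta,\beta_t)$ be a place where this stem has value $1$, and let $a\in N(\beta,u^+)\cap\theta_\eta$. We need that $w'\forces\alpha\notin\dot A^\eta_a$.

If $a\in N(\beta,\bar u)$, choose $p\in g_u$ such that $a$ is in the side part of $\pi(p)$ at $\eta$. The stems of $\pi(p)$ are shorter than $\beta$, so already $r_u$ forces $\alpha\notin\dot A^\eta_a$. If $a\notin N(\beta,\bar u)$, then by genericity some member of $G(w',\beta_{t+1},u^+)$ decides whether $\alpha\in\dot A^\eta_a$. A positive decision would make $(\pi^{-1}(\eta),\alpha,\pi^{-1}(a))$ a conflict with first entry below $\xi$. So the decision is negative.
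\end{proof}

For each $u\in T_t$ such that $(u,t)$ has a conflict, choose one, say $(\xi,\alpha,a)$, with $\xi$ least. Add $v=u\cup\{t\}$ to the tree, with $\xi_v=\xi$ and $h^{t+1}_v=H^t_u$. This defines $T_{t+1}$. Requirement (ii) for the new nodes is Claim \ref{alive}, and the other requirements are immediate. This completes the construction.

\medskip
\noindent{\em The contradiction.} Let $T=\bigcup_{t<\kappa}T_t$. For $u\in T$, let $S(u)$ be the set of $t$ such that $u\in T_t$ and $(u,t)$ has a conflict.

\begin{claim}
$S(\emptyset)=\kappa$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $a=\min I_0$. Then $a<\mu$ and $a\in N_1$. Also $a\notin N_0$, since $\sigma_0$ moves $a$ and fixes $N_0$ pointwise. For any $t$ the filter $H^t_\emptyset$ contains $p^*$. By genericity it contains an extension of $p^*$ which forces $\dot f_a(\beta)=\varepsilon$ for some $\varepsilon<\nu$. Because $\beta<\beta_t$ are good, $\nu\cdot\beta=\beta$ and $\beta+\varepsilon<\beta_t$. So $(\lambda,\beta+\varepsilon,a)$ is a conflict for $(\emptyset,t)$.
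\end{proof}

\begin{claim}
If $u\in T$ and $S(u)$ is stationary, then $S(v)$ is stationary for some immediate successor $v$ of $u$ in $T$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $n=|u|$. We have $\beta_t=t$ for club many $t$, and $|N_{n+1}|=\nu$. So by Fodor's lemma there are a stationary $S\subseteq S(u)$ and a triple $(\xi,\alpha,a)$ which is the chosen conflict for $(u,t)$ for every $t\in S$. Let $s=\min S$ and $v=u\cup\{s\}$. Then $\xi_v=\xi$ and $h^{s+1}_v=H^s_u$.

Let $a'=\sigma_n(a)$. The embedding $\sigma_n$ fixes $\xi$, $\theta_\xi$ and $\alpha$. If $a'$ were equal to $a$, it would lie in $N(\beta,n+1)\cap N(\beta,n\cup\{n+1\})$, which is $N_n$ by Lemma \ref{hulls}(1). So $a'\neq a$. Since $a<\theta_\xi$ and $a\notin N_n$, Lemma \ref{hulls}(2) gives $\theta_\xi\geq\mu$. Hence $\dot A^\xi_a\cap\dot A^\xi_{a'}$ is forced to be bounded. This is admissibility if $\xi<\lambda$, and the choice of the names if $\xi=\lambda$.

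Let $t\in S$ with $t>s$, and suppose that $(v,t)$ has no conflict. The filter $g_{v\cup\{t\}}$ is $N_{n+2}$-generic, the model $N_{n+2}$ contains $\xi$, $a$ and $a'$, and $N_{n+2}\cap\kappa=\beta$. So some $p\in g_{v\cup\{t\}}$ forces
\[
\dot A^\xi_a\cap\dot A^\xi_{a'}\subseteq\beta.
\]
Then $p\hook\xi$ forces this too, and $p\hook\xi\in H^t_v$ by Claim \ref{alive}.

On the other hand, $H^s_u=h^{s+1}_v\subseteq H^t_v$ by (iii) and \eqref{eq1}. So some member of $H^t_v$ forces $\alpha\in\dot A^\xi_a$. Some member of $H^t_u$ also forces $\alpha\in\dot A^\xi_a$. So by \eqref{eq2} some member of $H^t_v$ forces $\alpha\in\dot A^\xi_{a'}$. As $\alpha\geq\beta$ and $H^t_v$ is a filter, this is impossible. Thus $S\setminus\{s\}\subseteq S(v)$.
\end{proof}

By the last two claims $T$ has an infinite branch $u_0,u_1,u_2,\dots$. By (i), $\xi_{u_0}>\xi_{u_1}>\xi_{u_2}>\cdots$ is an infinite descending sequence of ordinals. This contradiction proves the theorem.
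\end{proof}

\subsection{The Model}

\begin{proof}[Proof of Theorem \ref{main}]
By $\GCH$, $\lambda^{<\lambda}=\lambda$. Use the usual bookkeeping to define an iteration of length $\lambda$ in which every sequence of fewer than $\lambda$ nice $\P_\xi$-names for subsets of $\kappa$, for any $\xi<\lambda$, is treated at some stage $\eta\geq\xi$. A sequence of length less than $\mu$ is used as it is. A longer one is replaced by names which have the same values if these have pairwise bounded intersections, and which are empty otherwise. The iteration is admissible.

By Lemma \ref{basic}, cardinals and cofinalities are preserved and $2^\nu=\kappa$ remains true. Counting nice names gives $2^\kappa\leq\lambda$ in $V[G]$. By the chain condition and the regularity of $\lambda$, every sequence of fewer than $\lambda$ subsets of $\kappa$ in $V[G]$ is given by nice $\P_\xi$-names for some $\xi<\lambda$. So it is treated at some stage. Work in $V[G]$.

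Let $\mathcal A$ be an almost disjoint family with $\kappa\leq|\mathcal A|<\lambda$, treated at stage $\eta$. The union of fewer than $\kappa$ members of $\mathcal A$ has bounded intersection with every other member, so its complement is unbounded. By Lemma \ref{generic} with $B=\kappa$, the set $X_\eta$ shows that $\mathcal A$ is not maximal. Hence $\mfa_\kappa=2^\kappa=\lambda$. For item (2), take the stage $\eta$ at which $\mathcal B$ is treated, and apply Lemma \ref{generic} to each $B\in\mathcal A\setminus\mathcal B$.

Next consider fewer than $\mu$ functions in $\kappa^\kappa$. The complements of their clubs of closure points are treated at some stage $\eta$. By Lemma \ref{generic}, $X_\eta$ is unbounded and is contained in each of these clubs modulo a bounded set. So $\alpha\mapsto\min(X_\eta\setminus(\alpha+1))$ eventually dominates all the given functions. Thus $\mfb_\kappa\geq\mu$.

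Finally, Theorem \ref{preserve} and Lemma \ref{transversal} give $\mfb_\kappa\leq\mu$ and $\mfd_\kappa=2^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
By Fact \ref{factE}(3), $L$ satisfies $\GCH$ and the existence of $E(\omega^4)$. Apply Theorem \ref{main} in $L$ with $\nu=\omega$. The forcing is $\sigma$-closed, so it preserves $\CH$.
\end{proof}

\section{Conclusion and Questions}

Theorem \ref{thmL} bounds the consistency strength of $\mfb_{\omega_1}<\mfa_{\omega_1}$ by a hypothesis which is compatible with $V=L$. I have not been able to remove this hypothesis, nor to show that any large cardinal is necessary. Arbitrarily long finite sets of indiscernibles do not suffice for the proof above. The successor step places an infinite tree on the blocks, and the final contradiction uses that the ordinals of $\bigcup_n N_n$ are well-founded.

\begin{question}
Is $\mfb_{\omega_1}<\mfa_{\omega_1}$ consistent relative to $\ZFC$ alone?
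\end{question}

In the models constructed here $\mfb_\kappa$ is weakly inaccessible. So they do not settle Question 14 of \cite{RS}, whose first instance is the following.

\begin{question}
Does $\mfb_{\omega_1}=\aleph_3$ imply $\mfa_{\omega_1}=\aleph_3$?
\end{question}

Lastly, Lemma \ref{transversal} shows that the property which keeps $\mfb_\kappa$ small in this paper also makes $\mfd_\kappa=2^\kappa$. A different idea is needed for the next question. Under $\CH$ it asks whether $\mfa(\I)$ can exceed all eighteen cardinals of \cite{Switzer}.

\begin{question}
Is $\mfd_{\omega_1}<\mfa_{\omega_1}$ consistent?
\end{question}

\begin{thebibliography}{99}

\bibitem{BMZ}
Taras Banakh, Micha{\l} Machura, and Lubomyr Zdomskyy.
\newblock On critical cardinalities related to $Q$-sets.
\newblock arXiv:1306.0204, 2013.

\bibitem{BHZ}
Andreas Blass, Tapani Hyttinen, and Yi Zhang.
\newblock Mad families and their neighbors.
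\newblock Preprint.

\bibitem{BS}
J\"org Brendle and Corey Bacal Switzer.
\newblock Higher dimensional cardinal characteristics for sets of functions II.
\newblock arXiv:2107.05947, 2021.

\bibitem{FS}
Vera Fischer and D\'aniel T. Soukup.
\newblock More ZFC inequalities between cardinal invariants.
\newblock arXiv:1802.02791, 2018.

\bibitem{JS}
Ronald B. Jensen and Robert M. Solovay.
\newblock Some applications of almost disjoint sets.
\newblock In {\em Mathematical Logic and Foundations of Set Theory}, pages 84--104. North-Holland, 1970.

\bibitem{Kanamori}
Akihiro Kanamori.
\newblock {\em The Higher Infinite}.
\newblock Second edition, Springer, 2003.

\bibitem{RS}
Dilip Raghavan and Saharon Shelah.
\newblock Two results on cardinal invariants at uncountable cardinals.
\newblock arXiv:1801.09369, 2018.

\bibitem{Sh84}
Saharon Shelah.
\newblock On cardinal invariants of the continuum.
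\newblock In {\em Axiomatic Set Theory}, Contemp. Math. 31, pages 183--207. Amer. Math. Soc., 1984.

\bibitem{Sh92}
Saharon Shelah.
\newblock Strong partition relations below the power set: consistency; was Sierpi\'nski right? II.
\newblock In {\em Sets, Graphs and Numbers}, Colloq. Math. Soc. J\'anos Bolyai 60, pages 637--668. North-Holland, 1992.

\bibitem{Silver}
Jack Silver.
\newblock The independence of Kurepa's conjecture and two-cardinal conjectures in model theory.
\newblock In {\em Axiomatic Set Theory}, Proc. Sympos. Pure Math. XIII, Part I, pages 383--390. Amer. Math. Soc., 1971.

\bibitem{Switzer}
Corey Bacal Switzer.
\newblock Higher dimensional cardinal characteristics for sets of functions.
\newblock arXiv:1909.07458, 2019.

\bibitem{scale}
$\mathfrak b_\kappa$-scale sets in the higher Baire space.
\newblock Preprint, arXiv:2612.30601, 2026.

\end{thebibliography}

\end{document}
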